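\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bk}{{\bf k}}
\newcommand{\bh}{{\bf h}}
\newcommand{\bp}{{\bf b}_+}
\newcommand{\bm}{{\bf b}_-}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cS}{\check{\mathscr S}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Quantum stochastic $R$ matrix]
{Quantum stochastic $\boldsymbol R$ matrix and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

For every $n$ we construct a quantum analogue of the stochastic $R$ matrix: a completely positive, trace preserving solution of the Yang--Baxter equation for $n$ species of bosons or fermions, given by a trace over a single $q$-boson. For $n=1$ it generates a $U_q(A^{(1)}_1)$-zero range process or the asymmetric simple exclusion process. For $n\ge2$ it generates a Lindblad dynamics that creates entanglement. We solve the fermionic model with step initial state in terms of a Schur process. As a consequence, for every $0<q<1$ the integrated currents of the $n$ species converge jointly to the top $n$ lines of the Airy line ensemble.

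\section{Introduction and main result}\label{sec:int}

Stochastic $R$ matrices are solutions of the Yang--Baxter equation whose entries are transition probabilities. They underlie many of the driven lattice gases whose steady states and current fluctuations are known exactly. Kuniba, Mangazeev, Maruyama and Okado \cite{KMMO} obtained such matrices from the symmetric tensor representations of $U_q(A^{(1)}_n)$, and with them a family of $n$-species zero range processes (ZRPs). Kuniba and Okado \cite{KO1,KO2} wrote the steady states as traces of $q$-boson operators. At $q=0$ such formulas had been derived from the tetrahedron equation \cite{KMO}, and \cite{KO1} ends by asking how the two approaches are related.

In this paper we use the tetrahedron equation at generic $q$ to build the dynamics itself. This leads to a different multispecies extension, which is a {\em quantum} Markov process, and whose joint current fluctuations can be determined for all $n$.

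Let $0<q<1$ and $p=\sqrt q$. With the $q$-boson operators (\ref{qb}) on the Fock space $F$, the matrix
\begin{equation}\label{u}
u=\begin{pmatrix}\bm&-p\bk\\ \bk&\bp\end{pmatrix}
\end{equation}
is unitary. We read $u_{ji}$ as the amplitude for a particle to go from site $i$ to site $j$ of a bond. Let $\mathscr L^{(a)}$ be its extension to any number of particles of species $a$. For fermions this is the 3D $L$ operator of \cite{BS}, which is the identity unless exactly one of the two sites holds a particle of species $a$. We let the $n$ species interact one after another with the {\em same} $q$-boson, and then discard it. A density matrix $\rho$ of the two sites is thereby sent to
\begin{equation}\label{S}
\cS(z)(\rho)=(1-z)\,\Tr_F\bigl(U(\rho\otimes z^{\bh})U^*\bigr),\qquad
U=\mathscr L^{(n)}\cdots\mathscr L^{(1)},\qquad 0\le z<1,
\end{equation}
where $\bh$ counts the quanta in $F$. We call $\cS(z)$ the {\em quantum stochastic $R$ matrix}. It is a quantum channel and satisfies the Yang--Baxter equation. Its derivative at $z=1$ gives a nearest neighbor Lindblad generator. In the fermionic case we call the resulting process the {\em $n$-species quantum ASEP}.

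Species $1$ on its own is the asymmetric simple exclusion process (ASEP), with rate $1/(1-q)$ to the right and $q/(1-q)$ to the left. The other species feel it through interference. For $n=2$, for example, the two fermions of a full site spread onto an empty neighboring site in an entangled state (Example \ref{ex:two}).

Start the process on $\Z$ from the {\em step state}, in which each site $i\le0$ holds one particle of every species and the other sites are empty. Let $J_a(x,t)$ be the number of particles of species $a$ found to the right of site $x$ when the occupation numbers are measured at time $t$. Let $\mathsf A_1(\tau)>\mathsf A_2(\tau)>\cdots$ be the stationary Airy line ensemble \cite{PS,CH}. Our main result is the following.

\begin{theorem}\label{th:main}
Fix $n\ge1$, $0<q<1$ and $-1<\nu<1$. Put $\chi=(1-\nu^2)/4$ and $x(\tau)=\lfloor\nu t+2\chi^{1/3}t^{2/3}\tau\rfloor$. Then, as $t\to\infty$,
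\begin{equation*}
\frac1{\chi^{2/3}t^{1/3}}\left(\frac{(t-x(\tau))^2}{4t}-J_a(x(\tau),t)\right)\longrightarrow\mathsf A_a(\tau)
\end{equation*}
in distribution, jointly for $a=1,\dots,n$ and any finite set of $\tau\in\R$.
\end{theorem}

For $n=1$ this is known. The one point case is due to Tracy and Widom \cite{TW}, and for several points see \cite{QS,ACH}. In the classical multispecies ASEP, the height function of the first $a$ species is again that of an ASEP, so each of them converges to a copy of the top line. Here the $a$th species converges to the $a$th line.

Theorem \ref{th:main} follows from an exact result at finite time, Theorem \ref{th:exact}. It couples the currents of all species, at all positions, with a Schur process \cite{OR}, and gives their conditional law at each position explicitly. The closest earlier results concern $n=1$. Borodin \cite{B} and Borodin and Olshanski \cite{BO} matched one point averages of the stochastic six vertex model and the ASEP with averages over determinantal processes. In \cite{BBW} the height function was identified with the top line of a Hall--Littlewood process, whose lower lines are auxiliary. The multilayer growth model of \cite{PS} is a classical analogue of our process at $q=0$.

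Integrable Lindblad equations have been constructed in \cite{ZE,LPP} among others. A quantum ASEP with random hopping amplitudes is studied in \cite{JKB,BEHM}, and Kardar--Parisi--Zhang scaling in Lindblad dynamics has recently been reported in \cite{WZGZ,LLLXP}. To our knowledge, the appearance of the lower Airy lines as currents of such a dynamics is new.

The proof of Theorem \ref{th:exact} uses neither the Bethe ansatz nor moment formulas. Species added after the first $n$ do not affect them, so we add very many. These absorb all quanta of the $q$-bosons, and so transfer the state of the $q$-bosons to the particles. A quantum group acting on the species and a dimension count then identify the resulting density matrix.

The paper is organized as follows. In Section \ref{sec:R} we establish the properties of $\cS(z)$ for bosons and fermions, give steady states on a ring, and relate the bosonic model to the ZRP of \cite{KMMO,KO1}. In Section \ref{sec:exact} we solve the fermionic model. In Section \ref{sec:airy} we prove Theorem \ref{th:main}. Section \ref{sec:sum} is a summary with open problems.

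We write $(z)_m=\prod_{j=0}^{m-1}(1-zq^j)$ and $\binom mj_{\!q}=(q)_m/((q)_j(q)_{m-j})$. The sum of the entries of an array $\alpha$ is $|\alpha|$, and $s_\lambda$ is the Schur function. A {\em channel} is a completely positive trace preserving map. Positive constants $c,C$ may change from line to line.

\section{Quantum stochastic $R$ matrix}\label{sec:R}

\subsection{3D $L$ operator}
Let $F$ be the Hilbert space with orthonormal basis $|m\rangle$, $m\ge0$, and set
\begin{equation}\label{qb}
\bh|m\rangle=m|m\rangle,\qquad\bk=p^{\bh},\qquad
\bm|m\rangle=\sqrt{1-q^m}\,|m-1\rangle,\qquad\bp=\bm^*.
\end{equation}
Then $\bk{\bf b}_\pm=p^{\pm1}{\bf b}_\pm\bk$, $\bp\bm=1-\bk^2$ and $\bm\bp=1-q\bk^2$. These relations show that (\ref{u}) is unitary on $\C^2\otimes F$.

Label the standard basis of $(\C^2)^{\otimes N}$ by words $w$ in the letters $1,2$. Let $u^{(j)}$ act as $u$ on the $j$th factor and on a common copy of $F$. The same relations give
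\begin{equation}\label{det}
u^{(2)}u^{(1)}(\mathsf v\otimes\phi)=\mathsf v\otimes\phi\qquad(\phi\in F),\qquad
\mathsf v=p|12\rangle-|21\rangle.
\end{equation}

Put $\theta=-p^{-1}$ for fermions and $\theta=p$ for bosons. We identify the state $|\sigma_1,\sigma_2\rangle$ having $\sigma_i$ particles of one species at site $i$ with the normalization of
\begin{equation}\label{sym}
\sum_w\theta^{\,\mathrm{inv}(w)}|w\rangle.
\end{equation}
The sum is over the words with $\sigma_i$ letters $i$, $\mathrm{inv}$ is the number of inversions, and $\sigma_i\le1$ for fermions. The unitary $u^{(N)}\cdots u^{(1)}$ preserves the span of these vectors, tensored with $F$. For fermions this is (\ref{det}). For bosons it holds because the span is the orthogonal complement of all vectors containing $\mathsf v$ in two adjacent factors. We define $\mathscr L$ to be the restriction.

Now take $n$ species. Let $W$ be the bosonic or fermionic Fock space of one site, $N_{i,a}$ the number of particles of species $a$ at site $i$, and $N_i=\sum_aN_{i,a}$. Let $\mathscr L^{(a)}$ act as $\mathscr L$ on species $a$ and on $F$. For fermions we use anticommuting operators $c_{i,a}$, so that
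\begin{align*}
\mathscr L^{(a)}=1&+(\bm-1)N_{1,a}(1-N_{2,a})+(\bp-1)(1-N_{1,a})N_{2,a}\\
&+\bk\,(c^*_{2,a}c_{1,a}-p\,c^*_{1,a}c_{2,a}).
\end{align*}
The Fock space of a chain is identified with $W\otimes W\otimes\cdots$ by ordering the creation operators according to their sites.

The unitary $U$ in (\ref{S}) conserves the number of particles of each species. For bosons we may therefore always restrict to a fixed total number, which makes the space of particles finite dimensional. Each entry of $u$ also obeys the conservation law
\begin{equation}\label{cons}
(\bh-N_2)\,U=U\,(\bh-N_1).
\end{equation}

\subsection{Yang--Baxter equation}
Let $\mathcal A$ be the algebra of operators on $W$ that preserve the total number of particles at the site. For fermions $\mathcal A=\bigoplus_j\mathrm{End}(\Lambda^j\C^n)$. It is commutative only when $n=1$.

\begin{theorem}\label{th:R}
For bosons and for fermions, the maps $\cS(z)$ with $0\le z<1$ are channels satisfying
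\begin{align}
\cS_{12}(z_1)\,\cS_{23}(z_1z_2)\,\cS_{12}(z_2)&=\cS_{23}(z_2)\,\cS_{12}(z_1z_2)\,\cS_{23}(z_1),\label{ybe}\\
\cS(z)(z^{N_2})&=z^{N_1}.\label{burke}
\end{align}
They preserve $\mathcal A\otimes\mathcal A$. On this algebra $\cS(z)$ extends analytically to $|z|<p^{-1}$, and $\cS(1)=\id$.
\end{theorem}

\begin{proof}
Since $U$ is unitary and $(1-z)z^{\bh}$ is a density matrix, $\cS(z)$ is a channel. By (\ref{cons}) we have $Uz^{\bh+N_2}U^*=z^{\bh+N_1}$, which gives (\ref{burke}).

Consider the $3\times3$ matrices $u_{[12]}=u\oplus1$ and $u_{[23]}=1\oplus u$. Indicating a copy of $F$ by a superscript, set
\begin{equation*}
g=u_{[12]}^1\,u_{[23]}^2\,u_{[12]}^3,\qquad g'=u_{[23]}^3\,u_{[12]}^2\,u_{[23]}^1.
\end{equation*}
Their entries define the representations of the quantized function algebra of $SU(3)$ attached to the two reduced words of the longest permutation. By Soibelman's theorem \cite{So} these are unitarily equivalent. That is, there is a unitary $\mathscr R$ on $F^{\otimes3}$, the 3D $R$ of \cite{KV}, with $\mathscr Rg_{ij}=g'_{ij}\mathscr R$ for all $i,j$. We have
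\begin{equation*}
g_{31}=g'_{31}=\bk_2\bk_3,\qquad g_{13}=g'_{13}=q\,\bk_1\bk_2.
\end{equation*}
Hence $\mathscr R$ commutes with $\omega=z_1^{\bh_1}(z_1z_2)^{\bh_2}z_2^{\bh_3}$.

Use (\ref{sym}) also for words in three letters. The inversions involving the letter $3$ depend only on the positions of that letter, and likewise for the letter $1$. So the $N$-fold products of $u_{[12]}$ and $u_{[23]}$ restrict to $\mathscr L_{12}$ and $\mathscr L_{23}$. Since $\mathscr R$ intertwines the $N$-fold products of $g$ and $g'$, we get the tetrahedron equation
\begin{equation*}
\mathscr R\,\mathscr L^1_{12}\mathscr L^2_{23}\mathscr L^3_{12}=\mathscr L^3_{23}\mathscr L^2_{12}\mathscr L^1_{23}\,\mathscr R.
\end{equation*}
Factors that differ both in the species and in the copy of $F$ commute. Multiplying over the species therefore gives the same equation for $U$. Conjugating $\rho\otimes\omega$ by its two sides and tracing over $F^{\otimes3}$ yields (\ref{ybe}).

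Finally, let $\Phi_m(\rho)=\Tr_F(U(\rho\otimes|m\rangle\langle m|)U^*)$. This channel preserves $\mathcal A\otimes\mathcal A$ by (\ref{cons}). If $\psi$ has definite values of $N_1$ and $N_2$, then (\ref{u}) gives
\begin{equation*}
U(\psi\otimes|m\rangle)=\psi\otimes|m-N_1+N_2\rangle+O(p^m)\qquad(m\to\infty).
\end{equation*}
Thus $\Phi_m=\id+O(p^m)$ on $\mathcal A\otimes\mathcal A$. The last assertion follows from $\cS(z)=\id+(1-z)\sum_mz^m(\Phi_m-\id)$.
\end{proof}

\begin{remark}
Written out as a linear map, $\cS(z)$ is a trace over $F$ of $2n$ layers, $n$ from $U$ and $n$ from $U^*$. Traces of this kind are a known source of solutions to the Yang--Baxter equation \cite{BS,M,KOS}. For fermionic layers they give the $R$ matrices of the antisymmetric tensor representations of type $A^{(1)}_{2n-1}$, in accordance with $\dim\mathcal A=\binom{2n}n$. The point of Theorem \ref{th:R} is that, in the form (\ref{S}), such a solution is a channel. We will not use the identification with the quantum affine algebra.
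\end{remark}

\subsection{Continuous time process and steady states}
On $\mathcal A\otimes\mathcal A$ define
\begin{equation}\label{gen}
h=-\cS'(1)=\sum_{m\ge0}(\Phi_m-\id).
\end{equation}
Each summand generates a semigroup of channels, hence so does $H=\sum_ih_{i,i+1}$ on a finite segment or ring. The master equation is
\begin{equation}\label{master}
\frac d{dt}\rho(t)=H\rho(t).
\end{equation}

On the ring $\Z_L$, a {\em sector} is specified by the number of particles of each species. Differentiating (\ref{burke}) gives $h(1)=N_2-N_1$, which telescopes around the ring. So the maximally mixed state of every sector is a steady state.

For fermions $\mathcal A$ is finite dimensional. Let $\mathscr S$ be $\cS$ followed by the exchange of the two factors, and set
\begin{equation*}
T(z)=\Tr_{\mathcal A}\bigl(\mathscr S_{0,L}(z)\cdots\mathscr S_{0,1}(z)\bigr)\in\mathrm{End}(\mathcal A^{\otimes L}).
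\end{equation*}
By the usual argument, (\ref{ybe}) and $\cS(1)=\id$ imply $[T(z),T(z')]=0$ and $H=-T(1)^{-1}T'(1)$.

\begin{proposition}\label{pr:one}
For $n=1$, (\ref{master}) is a classical Markov process in which $\gamma\ge1$ particles jump together to the right with rate $1/(1-q^\gamma)$ and to the left with rate $q^\gamma/(1-q^\gamma)$. For fermions $\gamma=1$ and the target site must be empty. For bosons any $\gamma$ up to the occupancy of the departure site is allowed.
\end{proposition}

After a reflection of the lattice, the bosonic process is the one species ZRP of \cite{KO1} with $\mu=q$ and $(a,b)=(q,1)$.

\begin{proof}
The fermionic rates are $\sum_mq^m$ and $\sum_mq^{m+1}$. For bosons, the rate from $|i,N-i\rangle$ to $|j,N-j\rangle$ with $j\ne i$ is
\begin{equation*}
r_N(i,j)=\sum_m\bigl\|\langle j,N-j|\mathscr L|i,N-i\rangle\,|m\rangle\bigr\|^2.
\end{equation*}
We must show that $r_N(i,j)=|1-q^{i-j}|^{-1}$. From (\ref{u}) and (\ref{sym}),
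\begin{align*}
r_N(i,0)&=\binom Ni_{\!q}\sum_{m\ge0}q^{im}(q^{m+1})_{N-i},\\
r_N(i,N)&=\binom Ni_{\!q}\sum_{m\ge0}q^{(N-i)(m+1)}(q^{m+1})_i.
\end{align*}
The $q$-binomial theorem gives the claim in these two cases.

Tracing out the last letter of the word commutes with $\Phi_m$, because $u^{(N)}$ acts last and is unitary. In $|i,N-i\rangle$ that letter equals $2$ with probability $(1-q^{N-i})/(1-q^N)$. Hence, for $0\le j<N$ and $j\ne i-1,i$,
\begin{align*}
&(1-q^{N-j})\,r_N(i,j)+(q^{N-j-1}-q^N)\,r_N(i,j+1)\\
&\qquad=(1-q^{N-i})\,r_{N-1}(i,j)+(q^{N-i}-q^N)\,r_{N-1}(i-1,j).
\end{align*}
Together with the two cases above, this determines $r_N$ from $r_{N-1}$. The function $|1-q^{i-j}|^{-1}$ satisfies the recursion.
\end{proof}

\begin{example}\label{ex:two}
Take $n=2$ fermions. A bond with one or three particles has one mobile particle, which hops as in the ASEP. For two particles let
\begin{equation*}
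|D_i\rangle=c^*_{i,1}c^*_{i,2}|0\rangle,\qquad
|S\rangle=\frac{c^*_{1,1}c^*_{2,2}-p\,c^*_{1,2}c^*_{2,1}}{\sqrt{1+q}}\,|0\rangle.
\end{equation*}
These are the vectors (\ref{sym}) with $N=2$ and $\theta=p$. So the jumps $D_1\to S$ and $S\to D_2$ have rate $1/(1-q)$, and their reverses have rate $q/(1-q)$. The jump $D_1\to D_2$ has rate $1/(1-q^2)$, and its reverse has rate $q^2/(1-q^2)$. The three dimensional orthogonal complement is at rest. Its coherences with the entangled state $|S\rangle$ decay at rate $(1+q)/(1-q)$, since $\langle S|U|S\rangle=1-(1+q)\bk^2$.
\end{example}

\section{Exact solution for the step state}\label{sec:exact}

From now on the particles are fermions.

\subsection{Circuits and the Schur process}
Take the sites $-k<i\le l$ in the step state. Attach lines $A_1,\dots,A_k$ to the full sites, numbered from right to left, and lines $B_1,\dots,B_l$ to the empty sites, numbered from left to right. Fix parameters $\xi_i,\eta_j\in(0,1)$ and a Young diagram $Y\subset[1,k]\times[1,l]$.

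Go through the cells $(i,j)\in Y$ in any order compatible with the componentwise partial order. When $(i,j)$ is reached, $A_i$ is the left neighbor of $B_j$. Apply $\cS(\xi_i\eta_j)$ to their two sites, and let the two lines exchange places. The final density matrix $\rho_n$ does not depend on the order chosen. For $n=1$ this is the stochastic six vertex model on $Y$.

For $-k\le x\le l$, let $J_a(x)$ be the number of particles of species $a$ at the sites $>x$ in the final state. In the final arrangement, let $k_x$ be the number of $A$-lines at sites $>x$, and $l_x$ the number of $B$-lines at sites $\le x$. Then $l_x-k_x=x$, and the points $(k_x,l_x)$ run along the boundary of $Y$.

Consider sequences of partitions $\bl=(\lambda(x))_{-k\le x\le l}$ with $\lambda(-k)=\lambda(l)=\emptyset$, subject to two rules.
\begin{itemize}
\item If $B_j$ ends at site $x$, then $\lambda(x)/\lambda(x-1)$ is a vertical strip. Call its size $\beta_j$.
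\item If $A_i$ ends at site $x$, then $\lambda(x-1)/\lambda(x)$ is a vertical strip. Call its size $\alpha_i$.
\end{itemize}
We call $(\alpha,\beta)$ the {\em type} of $\bl$. The line $B_j$ ends to the left of $A_i$ exactly when $(i,j)\in Y$. So the skew Cauchy identity gives
\begin{equation}\label{cauchy}
\sum_{\bl}\xi^\alpha\eta^\beta=\prod_{(i,j)\in Y}\frac1{1-\xi_i\eta_j}=:Z.
\end{equation}
The probability measure $\mathbb P(\bl)=\xi^\alpha\eta^\beta/Z$ is a Schur process \cite{OR}. It depends on neither $n$ nor $q$.

\begin{theorem}\label{th:exact}
The occupation numbers measured in $\rho_n$ can be coupled with the Schur process so that, for every $x$,
\begin{equation}\label{exact}
\mathbb E\Bigl[\,\prod_{a=1}^nw_a^{\,k_x-J_a(x)}\Bigm|\bl\Bigr]
=\frac{s_{\lambda(x)}(w_1,qw_2,\dots,q^{n-1}w_n,q^n,q^{n+1},\dots)}{s_{\lambda(x)}(1,q,q^2,\dots)}.
\end{equation}
In this coupling, for every $x$ and $d\ge0$,
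\begin{equation}\label{tail}
\mathbb P\Bigl(\max_{a\le n}\bigl|J_a(x)-k_x+\lambda_a(x)\bigr|\ge d\Bigr)\le\frac{p^d}{(p)_\infty^n}.
\end{equation}
\end{theorem}

The proof is given in Section \ref{ss:proof}. The right side of (\ref{exact}) is the generating function of the numbers of entries $1,\dots,n$ in a random semistandard tableau of shape $\lambda(x)$, each entry $b$ having weight $q^{b-1}$. Such measures on tableaux are studied in \cite{G}.

\begin{example}
Let $Y$ be one cell. Then $\lambda(0)=(1^m)$, with $m$ distributed as the initial number of quanta. By (\ref{exact}), the conditional probability of $J_1(0)=J_2(0)=0$ is $(1-q^m)(1-q^{m-1})$. This agrees with $\|\bm^2|m\rangle\|^2$.
\end{example}

\subsection{Quantum group symmetry}
We now let the number of species be an arbitrary $r$. For $1\le a<r$, put
\begin{gather*}
K_{i,a}=p^{N_{i,a}-N_{i,a+1}},\qquad K_a=\prod_iK_{i,a},\\
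f_a=\sum_i\Bigl(\prod_{j<i}K_{j,a}^{1/2}\Bigr)c^*_{i,a+1}c_{i,a}\Bigl(\prod_{j>i}K_{j,a}^{-1/2}\Bigr),\qquad e_a=f_a^*.
\end{gather*}
With the particle numbers as weights, these operators define a unitary representation of $U_p(\mathfrak{gl}_r)$ on a chain. It is the tensor power of $W=\bigoplus_{j=0}^rV_{(1^j)}$, where $V_\kappa$ is the irreducible module of highest weight $\kappa$. A vector is {\em invariant} if it is killed by all $e_a,f_a$ and fixed by all $K_a$. The step vector $\Omega_r$ is invariant.

The next lemma is a form of quantum skew Howe duality (cf.\ \cite{CKM}).

\begin{lemma}\label{le:sym}
The operator $U$ on any two adjacent sites commutes with $U_p(\mathfrak{gl}_r)$.
\end{lemma}

\begin{proof}
Since $U$ conserves the weights, it suffices to treat a chain of two sites. The factors $\mathscr L^{(b)}$ with $b\ne a,a+1$ commute with $f_a$. By unitarity, it remains to show that $f_a$ commutes with $\mathscr L^{(a+1)}\mathscr L^{(a)}$. We distinguish the total number of particles of these two species. For $0$ or $4$ particles there is nothing to prove.

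For $1$ or $3$ particles, the nonzero actions of $f_a$ are
\begin{equation*}
c^*_{i,a}|0\rangle\mapsto c^*_{i,a+1}|0\rangle,\qquad
c^*_{1,a}c^*_{2,a}c^*_{i,a+1}|0\rangle\mapsto-c^*_{i,a}c^*_{1,a+1}c^*_{2,a+1}|0\rangle.
\end{equation*}
On all these vectors $\mathscr L^{(a+1)}\mathscr L^{(a)}$ acts by $u$ on the index $i$.

For $2$ particles,
\begin{equation*}
f_a\,c^*_{1,a}c^*_{2,a}|0\rangle=p^{-1/2}\bigl(p\,c^*_{1,a}c^*_{2,a+1}-c^*_{2,a}c^*_{1,a+1}\bigr)|0\rangle,
\end{equation*}
which is a multiple of $\mathsf v$ in (\ref{det}). So $\mathscr L^{(a+1)}\mathscr L^{(a)}$ is the identity on the three dimensional module generated by $c^*_{1,a}c^*_{2,a}|0\rangle$ under $e_a,f_a$. Being unitary, it preserves the orthogonal complement. That complement is a submodule on which $K_a=1$, so $f_a$ vanishes there.
\end{proof}

\begin{lemma}\label{le:red}
Cut the chain into two parts. Let $V$ be an irreducible submodule of the left part, and $V'$ the space of the right part. If $\psi\in V\otimes V'$ is an invariant unit vector, then
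\begin{equation*}
\Tr_{V'}|\psi\rangle\langle\psi|=\frac{q^D}{\Tr_V\,q^D},\qquad D=\sum_{i\ \mathrm{left}}\ \sum_{a=1}^r(a-1)N_{i,a}.
\end{equation*}
\end{lemma}

\begin{proof}
We omit the index $a$. From $(e\otimes K^{-1/2}+K^{1/2}\otimes e)\psi=0$ and $(K\otimes K)\psi=\psi$ we get $(1\otimes e)\psi=-p^{-1}(e\otimes1)\psi$. Similarly $(1\otimes f)\psi=-p(f\otimes1)\psi$. For $\varrho=\Tr_{V'}|\psi\rangle\langle\psi|$ it follows that
\begin{equation*}
e\varrho=-p\,\Tr_{V'}|(1\otimes e)\psi\rangle\langle\psi|
=-p\,\Tr_{V'}|\psi\rangle\langle(1\otimes f)\psi|=q\,\varrho e.
\end{equation*}
Taking adjoints gives $\varrho f=qf\varrho$. The operator $q^D$ obeys the same two relations, and both $\varrho$ and $q^D$ commute with $K$. By Schur's lemma $q^{-D}\varrho$ is a scalar.
\end{proof}

\subsection{Proof of Theorem \ref{th:exact}}\label{ss:proof}
Let $\mathcal F=\bigotimes_{(i,j)\in Y}F$. Let $\mathcal F[\alpha,\beta]$ be the finite dimensional subspace on which $\sum_j\bh_{ij}=\alpha_i$ and $\sum_i\bh_{ij}=\beta_j$. The initial state of the $q$-bosons is $\omega=Z^{-1}\prod_Y(\xi_i\eta_j)^{\bh_{ij}}$. On $\mathcal F[\alpha,\beta]$ it is the scalar $\xi^\alpha\eta^\beta/Z$.

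Let $\mathbb U_r$ be the ordered product of the operators $U$ over $Y$, for $r$ species. Then
\begin{equation*}
\rho_r=\Tr_{\mathcal F}\bigl(\mathbb U_r(|\Omega_r\rangle\langle\Omega_r|\otimes\omega)\mathbb U_r^*\bigr).
\end{equation*}
Reordering commuting factors gives $\mathbb U_r=\mathbb L^{(r)}\cdots\mathbb L^{(1)}$, where $\mathbb L^{(a)}$ is the product of the $\mathscr L^{(a)}$ over $Y$. The factors with $a>n$ are unitary, act last, and commute with the occupation numbers of the species $1,\dots,n$. Hence {\em these occupation numbers have the same joint law in $\rho_r$ for all $r\ge n$}. We will let $r\to\infty$.

Let $\mathcal S_r$ be the space of invariant vectors with $k$ particles of each species that are supported on configurations satisfying
\begin{equation}\label{constr}
J_a(x)\le k_x\qquad\text{for all }a\text{ and }x.
\end{equation}
Let $\mathcal S_r[\alpha,\beta]$ be the subspace with $r-\alpha_i$ particles at the final site of $A_i$ and $\beta_j$ particles at the final site of $B_j$.

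\begin{lemma}\label{le:basis}
The space $\mathcal S_r[\alpha,\beta]$ has an orthonormal basis $\psi_{\bl}$, indexed by the sequences $\bl$ of type $(\alpha,\beta)$ whose members have at most $r$ rows. Moreover
\begin{equation}\label{finite}
\Bigl\langle\psi_{\bl}\Bigm|\prod_{a=1}^rw_a^{\,k_x-J_a(x)}\Bigm|\psi_{\bl}\Bigr\rangle
=\frac{s_{\lambda(x)}(w_1,qw_2,\dots,q^{r-1}w_r)}{s_{\lambda(x)}(1,q,\dots,q^{r-1})}.
\end{equation}
For $r\ge|\beta|$ we have $\dim\mathcal S_r[\alpha,\beta]=\dim\mathcal F[\alpha,\beta]$.
\end{lemma}

\begin{proof}
By the Pieri rule, $V_\kappa\otimes W$ is the multiplicity free orthogonal sum of the $V_{\kappa'}$ such that $\kappa'/\kappa$ is a vertical strip. Apply this site by site from the left. The invariant vectors with $k$ particles of each species then get an orthonormal basis indexed by chains
\begin{equation*}
\emptyset=\kappa(-k)\subset\cdots\subset\kappa(l)=(k^r)
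\end{equation*}
that grow by vertical strips. The size of the strip at $x$ is the number of particles at site $x$.

Fix $x$. The numbers $k-J_a(x)$ are the weights of the part of the chain to the left of the cut, so they preserve each irreducible summand $V\simeq V_{\kappa(x)}$ of that part. The component of an invariant vector in $V\otimes V'$ is invariant. If it is nonzero, Lemma \ref{le:red} shows that it gives positive probability to every weight of $V$. The smallest entry of a weight of $V_\kappa$ is $\kappa_r$. So an invariant vector satisfies (\ref{constr}) exactly when its expansion involves only chains with $\kappa_r(x)\ge k-k_x$ for all $x$.

For such a chain put $\lambda_a(x)=\kappa_a(x)-(k-k_x)$. At the site of a $B$-line, $k_x$ is unchanged and $\lambda$ gains a vertical strip, whose size is the number of particles there. At the site of an $A$-line, $k_x$ drops by one and $\lambda$ loses the complementary vertical strip, whose size is $r$ minus the number of particles. This gives the indexing, and (\ref{finite}) follows from Lemma \ref{le:red}.

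Since $|\lambda(x)|\le|\beta|$, the bound on the number of rows is void for $r\ge|\beta|$. The equality of dimensions is then the equality of the coefficients of $\xi^\alpha\eta^\beta$ in (\ref{cauchy}).
\end{proof}

Define $\Gamma_r\phi=(1\otimes\langle0|)\,\mathbb U_r(\Omega_r\otimes\phi)$ for $\phi\in\mathcal F$, where $|0\rangle$ is the vacuum of $\mathcal F$. The next lemma is an instance of asymptotic completeness of repeated interactions, in the spirit of \cite{KM}.

\begin{lemma}\label{le:empty}
If $\phi\in\mathcal F[\alpha,\beta]$, then $\Gamma_r\phi\in\mathcal S_r[\alpha,\beta]$, and $\|\Gamma_r\phi\|\to\|\phi\|$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The vector $\Gamma_r\phi$ is invariant by Lemma \ref{le:sym}. To see (\ref{constr}), perform first the gates in the rectangle $[1,k_x]\times[1,l_x]\subset Y$. After that, the only sites $>x$ that can be occupied are the $k_x$ sites carrying $A$-lines. No remaining gate acts on the bond $(x,x+1)$, so $J_a(x)\le k_x$.

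By (\ref{cons}), every gate conserves $\sum_j\bh_{ij}$ minus the number of particles on $A_i$. It also conserves $\sum_i\bh_{ij}$ plus the number of particles on $B_j$. Hence $\Gamma_r\phi\in\mathcal S_r[\alpha,\beta]$.

By the same conservation law, $\mathbb L^{(a)}$ lowers the total number of quanta by the number of particles of species $a$ that end on $B$-lines. Expand $\mathbb L^{(a)}$ into histories of the particles. Suppose that in some history a particle leaves an $A$-line, and let $i$ be the smallest index of such a line. The $B$-lines crossing $A_i$ have so far met only $A_1,\dots,A_{i-1}$, so they arrive empty. Thus $A_i$ ends empty, and the number of quanta drops.

So the number of quanta stays the same only in the history in which every particle keeps to its line. Its amplitude is $\prod_Y\bk_{ij}$. With $m$ quanta present, this has probability $q^m$.

Now let $\|\phi\|=1$ and measure the occupation numbers of each species after its passage. This does not change the probability $\|\Gamma_r\phi\|^2$ of ending in the vacuum. Given the earlier outcomes, the number of quanta is definite. If it is positive, the next species lowers it with probability at least $1-q$. So $\|\Gamma_r\phi\|^2$ is at least the probability of $|\beta|$ or more successes in $r$ independent trials with success probability $1-q$. This tends to $1$.
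\end{proof}

\begin{proof}[Proof of (\ref{exact})]
By Lemma \ref{le:empty}, $\Gamma_r^*\Gamma_r\to1$ on the finite dimensional space $\mathcal F[\alpha,\beta]$. For large $r$ the target $\mathcal S_r[\alpha,\beta]$ has the same dimension. Therefore
\begin{equation*}
\Bigl\|\,\Gamma_r\Pi_{\alpha,\beta}\Gamma_r^*-\sum_{\bl\ \text{of type}\ (\alpha,\beta)}|\psi_{\bl}\rangle\langle\psi_{\bl}|\,\Bigr\|_1\longrightarrow0,
\end{equation*}
where $\Pi_{\alpha,\beta}$ projects onto $\mathcal F[\alpha,\beta]$ and $\|\cdot\|_1$ is the trace norm. For each $d$, the operator
\begin{equation*}
\rho_r-\sum_{|\beta|\le d}Z^{-1}\xi^\alpha\eta^\beta\,\Gamma_r\Pi_{\alpha,\beta}\Gamma_r^*
\end{equation*}
is positive, and its trace tends to $\mathbb P(|\beta|>d)$. Letting $d\to\infty$ we obtain
\begin{equation}\label{state}
\Bigl\|\,\rho_r-\sum_{\bl}\mathbb P(\bl)\,|\psi_{\bl}\rangle\langle\psi_{\bl}|\,\Bigr\|_1\longrightarrow0\qquad(r\to\infty),
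\end{equation}
where the sum is over the sequences with at most $r$ rows.

For each $r$, sample $\bl$ from $\mathbb P$ and measure the occupation numbers of the first $n$ species in $\psi_{\bl}$. If $\bl$ has more than $r$ rows, assign them arbitrarily. There are only finitely many outcomes, so these joint laws converge along a subsequence. By (\ref{state}), the limit is a coupling of $\mathbb P$ with the law in $\rho_n$. Setting $w_a=1$ for $a>n$ in (\ref{finite}) and letting $r\to\infty$ gives (\ref{exact}).
\end{proof}

\begin{proof}[Proof of (\ref{tail})]
For a semistandard tableau $\mathsf T$ of shape $\lambda$, let $d_{ab}$ be the number of entries $b$ in row $a$. Put $\Delta=\sum_{a\le n}\sum_{b>a}d_{ab}$. For $a\le n$, the number of entries $a$ in $\mathsf T$ differs from $\lambda_a$ by at most $\Delta$.

For each $a\le n$, replace all entries of row $a$ by $a$. The result $\mathsf T^0$ is semistandard. The tableau $\mathsf T$ is determined by $\mathsf T^0$ and the $d_{ab}$ with $a\le n$ and $b>a$. Its weight is that of $\mathsf T^0$ times $\prod q^{(b-a)d_{ab}}$. Hence
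\begin{equation*}
\mathbb E\,p^{-\Delta}\le\prod_{a\le n}\prod_{b>a}\frac1{1-p^{-1}q^{b-a}}=\frac1{(p)_\infty^n},
\end{equation*}
and Markov's inequality gives (\ref{tail}).
\end{proof}

\section{Airy line ensemble}\label{sec:airy}

\subsection{From circuits to continuous time}
Fix $t>0$ and put $M=\lfloor t/\varepsilon\rfloor$. Apply $2M$ layers of gates to the step state on $\Z$, where layer $j$ consists of $\cS(1-\varepsilon)$ on all bonds $(x,x+1)$ with $x\equiv j-1\bmod2$. A gate on two full sites or two empty sites does nothing. So this is the circuit of Section \ref{sec:exact} with
\begin{equation}\label{stair}
k=l=2M,\qquad Y=\{(i,j):i+j\le2M+1\},\qquad\xi_i=\eta_j=\xi:=\sqrt{1-\varepsilon}.
\end{equation}
Let $\rho^\varepsilon$ be its output. Let $\rho^{(\ell)}(t)$ solve (\ref{master}) on the segment $-\ell<i\le\ell$, starting from the step state, with the other sites frozen.

\begin{lemma}\label{le:lim}
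The limits $\lim_{\ell\to\infty}\rho^{(\ell)}(t)$ and $\lim_{\varepsilon\to0}\rho^\varepsilon$ exist in trace norm and are equal.
\end{lemma}

The common limit is the state at time $t$ referred to in Theorem \ref{th:main}.

\begin{proof}
All states that occur commute with every $N_i$. On such operators $\cS(1-\varepsilon)-\id$ has norm at most $C\varepsilon$, and it kills the blocks in which its two sites are both empty or both full.

Let $\rho^{\varepsilon,\ell}$ be the output when only the gates inside the segment are kept. During this evolution, let $P_i$ be the probability that some site $\ge i$ is occupied. For $i\ge2$ it is changed only by a gate on $(i-1,i)$, and by at most $C\varepsilon P_{i-1}$. So at all stages
\begin{equation*}
P_\ell\le\binom{2M}{\ell-1}(C\varepsilon)^{\ell-1}\le\frac{(2Ct)^{\ell-1}}{(\ell-1)!}.
\end{equation*}
The same bound holds for vacancies at the left end.

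Write $\rho^\varepsilon-\rho^{\varepsilon,\ell}$ as a telescoping sum over the omitted gates, with the truncated evolution before each gate and the full evolution after it. Only gates on the two boundary bonds contribute. Therefore $\|\rho^\varepsilon-\rho^{\varepsilon,\ell}\|_1\le4Ct\,(2Ct)^{\ell-1}/(\ell-1)!$, uniformly in $\varepsilon$. For fixed $\ell$, Trotter's formula and (\ref{gen}) give $\rho^{\varepsilon,\ell}\to\rho^{(\ell)}(t)$.
\end{proof}

\subsection{Correlation kernel}
Set $G_{x,m}(v)=e^{tv}(1-v)^mv^{-m-x}$. For $x,x'\in\Z$ and $m,m'\ge0$, define
\begin{equation}\label{kernel}
\begin{split}
\mathcal K_t(x,m;x',m')={}&-\mathbf 1_{x>x'}\binom{x-x'}{m'-m}\\
&+\oint_0\frac{dv}{2\pi i}\oint_1\frac{dv'}{2\pi i}\,
\frac{G_{x,m}(v)}{G_{x',m'}(v')}\,\frac1{v(v'-1)(v'-v)},
\end{split}
\end{equation}
with small positively oriented circles around $0$ and $1$.

\begin{proposition}\label{pr:ct}
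Fix $t$ and a finite set of positions $x$. The currents $J_a(x,t)$ can be coupled with random sequences $0\le m_1(x)<m_2(x)<\cdots$ so that the points $(x,m_a(x))$ form a determinantal process with kernel $\mathcal K_t$, and
\begin{equation}\label{tail2}
\mathbb P\Bigl(\max_{a\le n}|J_a(x,t)+a-1-m_a(x)|\ge d\Bigr)\le\frac{p^d}{(p)_\infty^n}.
\end{equation}
\end{proposition}

\begin{proof}
Take the Schur process for (\ref{stair}), and put $\Psi_x(z)=(1+\xi z)^{l_x}(1+\xi/z)^{-k_x}$. By \cite{OR}, the points $(x,\lambda_a(x)-a)$ form a determinantal process whose kernel at $(x,y;x',y')$ is
\begin{equation*}
-\mathbf 1_{x>x'}\oint\frac{dw}{2\pi i}\frac{\Psi_x(w)}{\Psi_{x'}(w)}w^{y'-y-1}
+\oint\frac{dz}{2\pi i}\oint\frac{dw}{2\pi i}\frac{\Psi_x(z)}{\Psi_{x'}(w)}\frac{w^{y'}}{z^{y+1}(z-w)},
\end{equation*}
with $\xi<|w|<|z|<\xi^{-1}$. Put $m_a(x)=k_x-\lambda_a(x)+a-1$, which is nonnegative because $\lambda_1(x)\le k_x$. With $m=k_x-1-y$ we have
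\begin{equation*}
\Psi_x(z)\,z^{-y-1}=z^m(1+\xi z)^x\Bigl(\frac{1+\xi z}{z+\xi}\Bigr)^{k_x}.
\end{equation*}
The contours can be moved to $|z|=2$ and $|w|=1/2$ without crossing a pole. As $\varepsilon\to0$ we have $k_x(1-\xi)\to t/2$. So on these circles the last expression converges uniformly to $z^m(1+z)^xe^{t/(1+z)-t/2}$. The substitutions $v=1/(1+z)$ and $v'=1/(1+w)$ turn the limit of the double integral into that of (\ref{kernel}); the first one reverses the orientation. The single integral tends to the coefficient of $w^{m'-m}$ in $(1+w)^{x-x'}$. Thus the kernel converges pointwise to $\mathcal K_t$.

By Lemma \ref{le:lim}, the currents of the circuit converge in law to the $J_a(x,t)$. This and (\ref{tail}) hold for every number of species, so each $m_a(x)$ is tight as $\varepsilon\to0$. Any subsequential limit of the couplings in Theorem \ref{th:exact} has the required properties.
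\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
By (\ref{tail2}) we may replace $J_a(x,t)$ by $m_a(x)$. What remains is a saddle point analysis of (\ref{kernel}), of a kind familiar from the totally asymmetric exclusion process.

Put $v_\pm=(1\pm\nu)/2$, so that $\chi=v_+v_-$, and put $\sigma=(\chi/t)^{1/3}$. Introduce coordinates $(\tau,\zeta)$ by
\begin{equation*}
x=\nu t+2\chi^{1/3}t^{2/3}\tau,\qquad m=v_-^2t-v_-(x-\nu t)-\chi^{2/3}t^{1/3}\zeta.
\end{equation*}
Then $(t-x)^2/(4t)-m=\chi^{2/3}t^{1/3}(\zeta+\tau^2)$, and
\begin{equation}\label{dlog}
\frac d{dv}\log G_{x,m}(v)=\frac{-t(v-v_+)^2+(x-\nu t)(v-v_+)+\chi^{2/3}t^{1/3}\zeta}{v(1-v)}.
\end{equation}
Consequently, locally uniformly in $X,\tau,\zeta$,
\begin{equation*}
G_{x,m}(v_++\sigma X)/G_{x,m}(v_+)\longrightarrow e^{-X^3/3+\tau X^2+\zeta X}.
\end{equation*}

Deform the contours to the circles $|v|=v_+-\delta\sigma$ and $|v'-1|=v_--\delta\sigma$, where $\delta$ is a large constant. For $\tau$ bounded and $\zeta$ bounded below, we have $m\le v_-^2t+Ct^{2/3}$ and $m+x\le v_+^2t+Ct^{2/3}$. On the first circle $|1-v|\ge v_-+\delta\sigma$, and on the second $|v'|\ge v_++\delta\sigma$. So, along the respective circles,
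\begin{align*}
\frac{d\log|G_{x,m}(v)|}{d\,\mathrm{Re}\,v}&=t-\frac m{|1-v|^2}\ge t^{2/3},\\
\frac{d\log|G_{x,m}(v')|}{d\,\mathrm{Re}\,v'}&=t-\frac{m+x}{|v'|^2}\ge t^{2/3},
\end{align*}
provided that $\delta$, and then $t$, are large enough. With $v_0=v_+-\delta\sigma$ and $v_0'=v_++\delta\sigma$, this gives
\begin{equation}\label{gauss}
\left|\frac{G_{x,m}(v)}{G_{x',m'}(v')}\right|\le\frac{G_{x,m}(v_0)}{G_{x',m'}(v_0')}\,
e^{-ct^{2/3}(|v-v_0|^2+|v'-v_0'|^2)}.
\end{equation}
Also $|v'-v|\ge2\delta\sigma$. So dominated convergence applies to the double integral in the variables $v=v_++\sigma X$ and $v'=v_++\sigma X'$.

Multiply the kernel by $G_{x',m'}(v_+)/G_{x,m}(v_+)$, which does not change the process. The binomial coefficient in (\ref{kernel}) becomes the probability of $m'-m$ successes in $x-x'$ trials with success probability $v_-$, to which the local central limit theorem applies. Hence $\chi^{2/3}t^{1/3}$ times the new kernel converges, locally uniformly in $\zeta,\zeta'$, to
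\begin{equation*}
-\mathbf 1_{\tau>\tau'}\frac{e^{-\frac{(\zeta-\zeta')^2}{4(\tau-\tau')}}}{\sqrt{4\pi(\tau-\tau')}}
+\int_{-\delta+i\R}\frac{dX}{2\pi i}\int_{\delta+i\R}\frac{dX'}{2\pi i}\,
\frac{e^{X'^3/3-\tau'X'^2-\zeta'X'}}{e^{X^3/3-\tau X^2-\zeta X}}\,\frac1{X'-X}.
\end{equation*}
Writing $(X'-X)^{-1}=\int_0^\infty e^{-s(X'-X)}ds$ shows that, up to conjugation and transposition, this is the extended Airy kernel \cite{PS} at the points $(\tau,\zeta+\tau^2)$ and $(\tau',\zeta'+\tau'^2)$. So the rescaled point process converges in distribution, in the vague topology, to $\{(\tau,\mathsf A_a(\tau)-\tau^2)\}$.

For $\zeta\ge0$, the estimate (\ref{gauss}) and integration of (\ref{dlog}) from $v_0$ to $v_0'$ give
\begin{equation*}
\mathcal K_t(x,m;x,m)\le Ct^{-1/3}\,\frac{G_{x,m}(v_0)}{G_{x,m}(v_0')}\le Ct^{-1/3}e^{-c\zeta}.
\end{equation*}
So the expected number of points above $\zeta$ at each position is at most $Ce^{-c\zeta}$, uniformly in large $t$. No point escapes to $+\infty$, and the limit has infinitely many points at each $\tau$. Therefore the $n$ highest points at each $\tau$, which correspond to $m_1(x),\dots,m_n(x)$, converge jointly to $\mathsf A_1(\tau)-\tau^2,\dots,\mathsf A_n(\tau)-\tau^2$. \qed

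\section{Summary and discussion}\label{sec:sum}

We have shown that a trace over one $q$-boson gives a channel satisfying the Yang--Baxter equation, for any number of bosonic or fermionic species (Theorem \ref{th:R}). For fermions in the step state we determined the density matrix through (\ref{state}), the law of the currents (Theorem \ref{th:exact}) and their scaling limit (Theorem \ref{th:main}).

Lemmas \ref{le:sym} and \ref{le:red} apply to every initial state made of full and empty sites. For all such states, the currents on a finite chain are within $O(1)$ of a family of ordered curves, the first of them being the ASEP height function. Only the identification of the law of these curves used the step state. We expect that in general $J_1+\cdots+J_a$ is governed by $a$ disjoint paths in the directed landscape, but we have not proved this.

Three other questions are left open. We have not determined the current fluctuations of the bosonic model, which has no local invariant state that could serve as a full site. We have not addressed uniqueness of the steady states on the ring. Finally, our multispecies processes differ from the classical ones of \cite{KMMO}, so the present construction does not derive the matrix product formulas of \cite{KO1,KO2} from the tetrahedron equation.

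\end{document}
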